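\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=28mm]{geometry}
\usepackage{booktabs,array}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_{\mathrm m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ft}{\mathfrak{t}}
\newcommand{\fs}{\mathfrak{s}}
\newcommand{\fr}{\mathfrak{r}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fx}{\mathfrak{x}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\Pois}{\operatorname{Pois}}

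\title[Components and singularities of Poisson schemes]{Irrational components and singularities of the scheme of Poisson structures on projective space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\Pois_n$ be the scheme of Poisson structures on $\PP^n$.
For every affine scheme $Z$ of finite type over $\Q$ and every sufficiently large $n$,
we show that $\Pois_n$ has an open subscheme isomorphic to an open subscheme of some $Z\times\A^m$ that surjects onto $Z$.
Hence every variety over $\overline{\Q}$ is stably birational to an irreducible component of the space of Poisson structures on a projective space,
and every singularity type defined over $\Q$ occurs.
In particular, the components need not be unirational or generically reduced.
The proof twists a torus-invariant Poisson structure so that all of its deformations remain invariant,
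and then encodes an incidence configuration in the Jacobi identity.
We also deduce that for large $n$ the projective variety of Poisson structures has odd cohomology and Chow groups of uncountable dimension.
\end{abstract}

\maketitle

\section{Introduction}

Schemes are of finite type over $\Q$ unless another field is named, and points are complex points.
Cohomology is singular cohomology of the space of complex points.
For $k\geq0$, set
$$
\fg^k=H^0\bigl(\PP^n,\textstyle\bigwedge^kT_{\PP^n}\bigr),
$$
and write $[\ ,\ ]$ for the Schouten bracket.
The Poisson structures on $\PP^n$ form the closed subscheme
$$
\Pois_n=\{\pi\in\fg^2:[\pi,\pi]=0\}\subset\fg^2 .
$$
It is a cone cut out by quadrics, and the group $G=\operatorname{PGL}_{n+1}$ acts on it.
Its points are the semiclassical limits of noncommutative deformations of $\PP^n$.

The problem of describing $\Pois_n$ and its irreducible components goes back to Bondal~\cite{Bondal} and Polishchuk~\cite{Polishchuk};
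see~\cite{Pym} for a survey.
For $n\leq2$ there are no equations.
For $n=3$ there are six components, by work of Cerveau--Lins Neto~\cite{CLN} and Loray--Pereira--Touzet~\cite{LPT}.
In higher dimension, components have been obtained from diagonal structures by Lima--Pereira~\cite{LP},
from elliptic structures by Pym--Schedler~\cite{PS},
and from deformations of toric log symplectic structures by Matviichuk--Pym--Schedler~\cite{MPS}.
These results describe components through explicit families of brackets.
They leave open two basic questions:
whether every component admits a rational parametrization,
and which singularities the scheme $\Pois_n$ can have.
To our knowledge, no component was known to be non-unirational.

The following theorem answers both questions.

\begin{theorem}\label{thm:main}
Let $Z$ be an affine scheme of finite type over $\Q$.
For every sufficiently large $n$, there exist an integer $m$,
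an open subscheme $U\subset Z\times\A^m$ whose projection to $Z$ is surjective,
and an open immersion
$$
U\hookrightarrow\Pois_n
$$
defined over $\Q$.
\end{theorem}

The statement is scheme-theoretic, and it holds in the Zariski topology.
It therefore controls both the birational types of the components and the local rings.
The corollaries below are proved in Section~\ref{sec:applications}.

\begin{corollary}\label{cor:birational}
Let $Y$ be an irreducible variety over $\overline{\Q}$.
For every sufficiently large $n$, some irreducible component of $(\Pois_n)_{\overline{\Q}}$ is generically reduced and birational to $Y\times\A^m$ for some $m$.
In particular, for all large $n$ there are components that are not unirational,
and there is no number field $F$ for which $\Pois_n(F)$ is Zariski dense.
\end{corollary}

Following Vakil~\cite{Vakil}, a \emph{singularity type} is a class of pointed schemes under the equivalence relation generated by smooth morphisms.

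\begin{corollary}\label{cor:murphy}
The schemes $\Pois_n$ satisfy Murphy's law over $\Q$:
every singularity type of finite type over $\Q$ occurs on $\Pois_n$ for all sufficiently large $n$.
Embedded components occur, and so do irreducible components of any prescribed multiplicity.
\end{corollary}

Let $X_n\subset\PP(\fg^2)$ be the reduced complex projective scheme of nonzero Poisson structures up to scale.
Results of Chen--Hu~\cite{ChenHu} transfer holomorphic forms on a single component of a projective variety to the cohomology and Chow groups of the whole variety.
They give the following consequence.

\begin{corollary}\label{cor:chow}
Fix $r\geq1$.
For every sufficiently large $n$, there is an integer $N\geq r$ such that
$$
h^{N,N-r}\bigl(\operatorname{Gr}^W_{2N-r}H^{2N-r}(X_n,\Q)\bigr)\geq1
$$
and the algebraically trivial classes in $\operatorname{CH}_{N-r}(X_n)\otimes\Q$ form a vector space of uncountable dimension.
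In particular, for all large $n$ the variety $X_n$ has nonzero odd cohomology and has no affine paving.
\end{corollary}

The dimension $n$ in Theorem~\ref{thm:main} grows with the length of a presentation of $Z$.
We do not determine the least $n$ for which a non-unirational component exists,
and we do not treat positive characteristic.

The main difficulty is to control \emph{all} deformations of a given Poisson structure.
Suppose that $\pi$ is invariant under a torus $T$ with Lie algebra $\ft$.
Then $\pi+\rho$ is Poisson for every $\rho\in\bigwedge^2\ft$;
this is the Poisson analogue of the cocycle twist of Artin--Schelter--Tate~\cite{AST}.
We show that for general $\rho$, every small deformation of $\pi+\rho$ is conjugate to a $T$-invariant one.
The weight-by-weight analysis is modelled on the deformation theory of diagonal structures in~\cite{LP,MPS}.
Here, however, $\pi$ is an arbitrary invariant structure, so the whole fixed scheme $\Pois_n^T$ becomes available.

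We then choose $T$ so that only a short list of monomials is invariant.
On an open subset of $\Pois_n^T$, the Jacobi identity reduces to prescribed incidences between points and lines in a plane.
Such incidence schemes are universal, by Mn\"ev~\cite{Mnev} and, in the scheme-theoretic form used here, Kapovich--Millson~\cite{KM}.
Transporting this universality to other moduli spaces is the strategy of~\cite{Vakil}.

Section~\ref{sec:torus} proves the reduction to invariant structures.
Section~\ref{sec:configurations} recalls the incidence configurations,
and Section~\ref{sec:construction} constructs the corresponding Poisson structures.
Section~\ref{sec:applications} proves the theorem and its corollaries.

\section{Torus-invariant Poisson structures}\label{sec:torus}

\subsection{Eliminating variables}

The next lemma will be used twice to pass from a first-order calculation to an equality of schemes.

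\begin{lemma}\label{lem:nakayama}
Let $M$ and $M'$ be finite-dimensional vector spaces,
let $Y\subset M\oplus M'$ be a closed subscheme, and let $y\in Y\cap M$.
Suppose that a vector-valued polynomial $\Phi$ on $M\oplus M'$ vanishes on $Y$ and on $M$,
and that $d\Phi_y$ is injective on $M'$.
Then $Y=Y\cap M$ as schemes in a neighbourhood of $y$.
\end{lemma}

\begin{proof}
Let $J$ be the ideal of $M$ in the local ring of $M\oplus M'$ at $y$, and let $\mathfrak n$ be the maximal ideal.
The components of $\Phi$ lie in $J$, and they span $J/\mathfrak nJ=(M')^*$.
By Nakayama's lemma they generate $J$.
Thus $J$ is contained in the ideal of $Y$.
\end{proof}

\subsection{Nonresonant structures}

Let $T\subset G$ be a diagonal torus with Lie algebra $\ft\subset\fg^1$.
Write $\fg^k_\chi$ for the weight space of a character $\chi$, so that $\Pois_n^T=\Pois_n\cap\fg^2_0$.
The Leibniz rule gives
\begin{equation}\label{eq:wedge}
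[\rho,\sigma]=\pm(\iota_\chi\rho)\wedge\sigma
\qquad\bigl(\rho\in\textstyle\bigwedge^2\ft,\ \sigma\in\fg^k_\chi\bigr),
\end{equation}
where $\iota_\chi\rho\in\ft$ is the contraction with $\chi$.
In particular, translation by $\bigwedge^2\ft$ preserves $\Pois_n^T$.

Call $\pi\in\Pois_n^T$ \emph{nonresonant} if the complex
\begin{equation}\label{eq:complex}
0\longrightarrow\fg^1_\chi\xrightarrow{\ [\pi,\,\cdot\,]\ }\fg^2_\chi
\xrightarrow{\ [\pi,\,\cdot\,]\ }\fg^3_\chi
\end{equation}
is exact for every $\chi\neq0$.
This amounts to finitely many lower bounds on ranks.
It defines an open subscheme $\Pois_n^{T,\mathrm{nr}}\subset\Pois_n^T$,
which is stable under scaling and under the centralizer $L$ of $T$ in $G$.

\begin{proposition}\label{prop:twist}
Suppose that $\dim T\geq4$.
For every $\pi\in\Pois_n^T$, there exists $\rho\in\bigwedge^2\ft_\C$ such that $\pi+\rho$ is nonresonant.
\end{proposition}

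\begin{proof}
We first show that a general $\rho$ is itself nonresonant.
Fix $\chi\neq0$ and set $\xi=\iota_\chi\rho$.
Contraction maps $\bigwedge^2\ft$ onto $\ker\chi$, so $\xi$ is a general element of $\ker\chi$.
Hence two homogeneous coordinates lie in the same eigenspace of $\xi$ only if the difference of their weights is proportional to $\chi$.
If an eigenspace had codimension at most two, all differences of weights would span a space of dimension at most three.
This is impossible, since they span $\ft^*$.
Thus the zero scheme of $\xi$ in $\PP^n$ has codimension at least three.

It follows that the Koszul complex $(\bigwedge^\bullet T_{\PP^n},\,\xi\wedge)$ has no cohomology sheaves in degrees at most two.
Its terms $\bigwedge^kT_{\PP^n}\cong\Omega^{n-k}_{\PP^n}(n+1)$ have no higher cohomology, by Bott's formula.
Therefore the complex of global sections $(\fg^\bullet,\,\xi\wedge)$ is exact in degrees at most two.
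Its differential preserves weights, and $\fg^0_\chi=0$.
By~\eqref{eq:wedge}, this is the exactness of~\eqref{eq:complex} for $\rho$.
Only finitely many $\chi$ occur, so a general $\rho$ is nonresonant.

The line $\rho+t\pi$ lies in $\Pois_n^T$.
By openness, $\rho+t\pi$ is nonresonant for some $t\neq0$, and then so is $\pi+t^{-1}\rho$.
\end{proof}

\subsection{An \'etale slice}

The group $L$ is a Levi subgroup of $G$.
Let $N^+$ and $N^-$ be the unipotent radicals of a pair of opposite parabolic subgroups with Levi factor $L$.
They are affine spaces over $\Q$, and multiplication gives an open immersion $N^-\times N^+\to G/L$.

\begin{proposition}\label{prop:slice}
The morphism
$$
\varphi:N^-\times N^+\times\Pois_n^{T,\mathrm{nr}}\longrightarrow\Pois_n,
\qquad(g_-,g_+,\pi)\longmapsto g_-g_+\pi,
$$
is \'etale.
\end{proposition}

\begin{proof}
We may work over $\C$.
The source is open in $G\times^L\Pois_n^{T,\mathrm{nr}}$, and $\varphi$ extends to a $G$-equivariant morphism on this space.
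It therefore suffices to consider a point $(1,1,\pi)$.
For each $\chi\neq0$, choose a complement to $[\pi,\fg^1_\chi]$ in $\fg^2_\chi$, and let $M'$ be the sum of these complements.
The tangent space of $N^-\times N^+$ is $\bigoplus_{\chi\neq0}\fg^1_\chi$.
By nonresonance, the action map of smooth varieties
$$
N^-\times N^+\times(\fg^2_0\oplus M')\longrightarrow\fg^2
$$
has bijective differential at $(1,1,\pi)$, so it is \'etale there.
The inverse image of $\Pois_n$ is $N^-\times N^+\times Y$, where $Y=\Pois_n\cap(\fg^2_0\oplus M')$.

For $\sigma\in\fg^2_0\oplus M'$, let $\Phi(\sigma)$ be the projection of $[\sigma,\sigma]$ to the nonzero weight spaces.
Then $\Phi$ vanishes on $Y$ and on $\fg^2_0$.
On $M'$, its differential at $\pi$ is $2[\pi,\,\cdot\,]$, which is injective by~\eqref{eq:complex}.
Lemma~\ref{lem:nakayama} shows that $Y=\Pois_n^T$ near $\pi$.
\end{proof}

\section{Incidence configurations}\label{sec:configurations}

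A \emph{configuration} consists of finite sets $\cP$ and $\cL$ and a subset $I\subset\cP\times\cL$.
Let $V=\Q^3$.
The realization scheme $R$ parametrizes nonzero vectors $\alpha_p\in V$ and nonzero covectors $\beta_\ell\in V^*$,
for $p\in\cP$ and $\ell\in\cL$, such that
\begin{equation}\label{eq:incidence}
\beta_\ell(\alpha_p)=0\qquad\text{for }(p,\ell)\in I.
\end{equation}
No condition is imposed on the pairs outside $I$.
A \emph{frame} is a quadruple of vectors any three of which form a basis.
An endomorphism of $V$ having each vector of a frame as an eigenvector is scalar.

The next lemma is a variant of the universality theorem of~\cite{Mnev,KM}.
We recall the von Staudt construction in order to obtain the two additional properties.

\begin{lemma}\label{lem:staudt}
For every affine scheme $Z$, there exist a configuration and an open subscheme
$$
R^\circ\cong Z\times\operatorname{GL}_3\times\Gm^{|\cP|+|\cL|-1}
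$$
of $R$ with the following properties.
\begin{enumerate}
\item Two disjoint quadruples in $\cP$ give frames at every point of $R^\circ$.
\item For some $(p,\ell)\notin I$, the function $\beta_\ell(\alpha_p)$ is zero on $R^\circ$.
\end{enumerate}
\end{lemma}

\begin{proof}
Clear denominators in the equations of $Z$, move negative terms to the other side,
and introduce a variable for each intermediate sum and product.
This presents $Z$ by equations
\begin{equation}\label{eq:elementary}
t=t't''+t''',
\end{equation}
in which each symbol is a coordinate or one of the constants $0,1$.

We first construct points and lines in $\PP(V)$.
Begin with four points, subject to the open condition that they form a frame.
Use $\operatorname{PGL}_3$ to place them at $(1:0:0)$, $(0:1:0)$, $(0:0:1)$ and $(1:1:1)$.
Adjoining the line through two everywhere distinct points does not change the scheme of projective realizations.
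The same holds for the intersection of two everywhere distinct lines.
Adjoin the six lines through pairs of frame points.
In affine coordinates $(x:y:1)$, they are $x=0$, $x=1$, $y=0$, $y=1$, $x=y$, and the line at infinity.
Adjoin a second copy of each frame point as the intersection of two of the three lines through it.
This gives (1).
Each copy automatically lies on the third line, which gives (2).

For each coordinate $t$, adjoin a point on the line $y=0$, subject to the open condition that it is not at infinity.
Write it as $(t:0:1)$.
The corresponding points for $t=0,1$ are intersections of the six lines.
Successive joins and intersections now give the line $x=t$, the point $(t:t:1)$, the line $y=t$,
the points $(0:t:1)$ and $(1:t:1)$, the line $y=tx$, and the point $(1:t:0)$.
At each step the two objects used are distinct for all values of $t$.

For an equation~\eqref{eq:elementary}, adjoin the line through $(0:t''':1)$ and $(1:t':0)$,
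and adjoin the intersection of $x=t''$ with $y=t$.
Declare this point and this line to be incident.
The resulting condition is exactly~\eqref{eq:elementary}.
Thus the normalized projective realizations satisfying our open conditions form the scheme $Z$.
Every point and line has a nowhere vanishing polynomial representative, obtained by cross products.
Restoring the linear group and the scalars gives $R^\circ$.
\end{proof}

\section{Poisson structures attached to a configuration}\label{sec:construction}

Fix a configuration with two disjoint quadruples in $\cP$.
Let $R'\subset R$ be the open subscheme on which both quadruples are frames.

\subsection{Variables and weights}

We define an affine space $\A^n\subset\PP^n$ by listing its linear functions.
They are spanned by $V$ and by the following variables:
$$
\begin{array}{ll}
a_p,\ b_p,\ x_p&\text{for }p\in\cP,\\
c_\ell,\ d_\ell,\ y_\ell,\ f_\ell,\ g_\ell,\ h_\ell\quad&\text{for }\ell\in\cL,\\
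e_{p\ell}&\text{for }(p,\ell)\notin I,\\
u_{r,i},\ z_{r,i}&\text{for each root $r$ and }1\leq i\leq n_r.
\end{array}
$$
Here the \emph{roots} are the variables $x_p$ and $f_\ell$,
and the $n_r$ are pairwise distinct positive integers.
Set $z_{r,0}=r$.
Thus
\begin{equation}\label{eq:dimension}
n=3+3|\cP|+6|\cL|+|\cP||\cL|-|I|+2\sum_rn_r.
\end{equation}

A \emph{block} is either one of these variables or the space $V$, which we denote by $v$ when it is regarded as a block.
Let $S$ be the torus that scales the blocks independently.
Its character group is the free abelian group on the blocks.
Its Lie algebra $\fs$ is spanned by their Euler vector fields $E_s$.
For $\beta\in V^*$, let $\partial_\beta$ be the corresponding constant vector field.
We use the following bivectors, where $(p,\ell)\notin I$ in the third and fourth rows.
\begin{equation}\label{eq:table}
\begin{array}{l@{\qquad}l}
\toprule
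\text{bivector}&S\text{-weight}\\
\midrule
A_p=\alpha_p\,b_p\,\partial_{a_p}\wedge\partial_{x_p}&v+b_p-a_p-x_p\\
B_\ell=c_\ell\,y_\ell\,\partial_{\beta_\ell}\wedge\partial_{d_\ell}&c_\ell+y_\ell-v-d_\ell\\
C_{p\ell}=e_{p\ell}\,c_\ell\,\partial_{x_p}\wedge\partial_{d_\ell}&e_{p\ell}+c_\ell-x_p-d_\ell\\
D_{p\ell}=b_p\,y_\ell\,\partial_{e_{p\ell}}\wedge\partial_{a_p}&b_p+y_\ell-e_{p\ell}-a_p\\
F_\ell=y_\ell\,g_\ell\,\partial_{f_\ell}\wedge\partial_{h_\ell}&y_\ell+g_\ell-f_\ell-h_\ell\\
H_{r,i}=u_{r,i}^2\,\partial_{z_{r,i-1}}\wedge\partial_{z_{r,i}}&2u_{r,i}-z_{r,i-1}-z_{r,i}\\
\bottomrule
\end{array}
\end{equation}
Write $w(A_p),w(B_\ell),\ldots$ for these weights.
They satisfy
\begin{equation}\label{eq:relation}
w(A_p)+w(B_\ell)=w(C_{p\ell})+w(D_{p\ell}).
\end{equation}
The bracket of $A_p$ with $B_\ell$ will impose the incidence equation.
The bracket of $C_{p\ell}$ with $D_{p\ell}$ will cancel it when $(p,\ell)\notin I$.
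The terms of types $F$ and $H$ will obstruct unwanted deformations and remove symmetries.

Let $K$ be the lattice spanned by the weights in~\eqref{eq:table}, and let $T\subset S$ be their common kernel.
The weights of types $A,B,C,F,H$ can be solved successively for $b_p,d_\ell,e_{p\ell},h_\ell,z_{r,i}$.
Hence they form a basis of $K$, and $T$ is a torus whose character group is free on
$$
v,\ a_p,\ x_p,\ c_\ell,\ y_\ell,\ f_\ell,\ g_\ell,\ u_{r,i}.
$$
In particular, $\dim T\geq4$.
If $\bar s$ denotes the class of $s-v$ modulo $K$, then
\begin{equation}\label{eq:classes}
\begin{gathered}
\bar v=0,\qquad\bar b_p=\bar a_p+\bar x_p,\qquad\bar d_\ell=\bar c_\ell+\bar y_\ell,
\qquad\bar e_{p\ell}=\bar x_p+\bar y_\ell,\\
\bar h_\ell=\bar y_\ell+\bar g_\ell-\bar f_\ell,\qquad
\bar z_{r,i}=2\bar u_{r,i}-\bar z_{r,i-1}.
\end{gathered}
\end{equation}
Thus distinct blocks have distinct $T$-weights.

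The torus $T$ contains the dilations of $\A^n$.
A dilation-invariant $k$-vector field on $\PP^n$ has homogeneous coefficients of degree $k$ on $\A^n$.
Conversely, every such field on $\A^n$ extends to $\PP^n$, since it is a sum of products of linear vector fields.
Therefore $\fg^2_0$ is the space of quadratic bivectors on $\A^n$ whose $S$-weights lie in $K$.

\begin{lemma}\label{lem:weights}
Up to sign, every nonzero element of $K$ of the form $s_1+s_2-s_3-s_4$, with the $s_i$ blocks,
is a weight in~\eqref{eq:table} or one of
\begin{equation}\label{eq:extra}
\begin{gathered}
v+e_{p\ell}-x_p-y_\ell,\qquad
x_p+e_{p'\ell}-x_{p'}-e_{p\ell},\qquad
y_\ell+e_{p\ell'}-y_{\ell'}-e_{p\ell},\\
e_{p\ell}+e_{p'\ell'}-e_{p\ell'}-e_{p'\ell},
\end{gathered}
\end{equation}
where $p\neq p'$ and $\ell\neq\ell'$.
\end{lemma}

\begin{proof}
Let $w$ be such an element, and expand it in the above basis of $K$.
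No nonzero multiple of a difference of two distinct blocks lies in $K$.

The coefficient of $u_{r,i}$ in $w$ is twice that of $w(H_{r,i})$.
If two weights of type $H$ occurred, then $w$ would be twice a difference of two blocks, which is impossible.
If only $w(H_{r,i})$ occurs, we may assume that its coefficient is $1$.
Then $w=2u_{r,i}-z_{r,i}-s$ for some block $s$.
Since $z_{r,i-1}-s\in K$, we have $w=w(H_{r,i})$.

Suppose that no weight of type $H$ occurs and that $w(F_\ell)$ does.
Then $f_\ell,g_\ell,h_\ell$ all occur in $w$, and $\pm w=s+g_\ell-f_\ell-h_\ell$.
As before, $s=y_\ell$.

In the remaining case, $w$ involves only $v$ and variables of types $a,b,c,d,e,x,y$.
Consider the graph with vertices $a_p,x_p,c_\ell,y_\ell$ and edges
$$
b_p=\{a_p,x_p\},\qquad d_\ell=\{c_\ell,y_\ell\},\qquad e_{p\ell}=\{x_p,y_\ell\}.
$$
By~\eqref{eq:classes}, the classes of the vertices are linearly independent,
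the class of an edge is the sum of the classes of its endpoints, and $\bar v=0$.
A nontrivial equality $\bar s_1+\bar s_2=\bar s_3+\bar s_4$ is therefore of one of three kinds.
It may equate $v$ plus an edge with the two endpoints.
It may split a path of length two into a vertex and an edge in its two ways.
Or it may equate the two pairs of opposite edges of a $4$-cycle.
Edges give $w(A_p)$, $w(B_\ell)$ and the first weight in~\eqref{eq:extra}.
Paths give $w(C_{p\ell})$, $w(D_{p\ell})$ and the next two.
The $4$-cycles give the last.
\end{proof}

We obtain a decomposition
$$
\fg^2_0=\fr\oplus\fm\oplus\fx.
$$
Here $\fr$ is the space of $S$-invariant bivectors,
$\fm$ is the sum of the weight spaces for the weights in~\eqref{eq:table},
and $\fx$ is the sum of the remaining weight spaces.
An element of $\fr\oplus\fm$ is uniquely of the form
\begin{equation}\label{eq:pi}
\pi=\rho+\sum_pA_p+\sum_\ell B_\ell
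+\sum_{(p,\ell)\notin I}(\gamma_{p\ell}C_{p\ell}+\delta_{p\ell}D_{p\ell})
+\sum_\ell\phi_\ell F_\ell+\sum_{r,i}\eta_{r,i}H_{r,i},
\end{equation}
with $\rho\in\fr$, $\alpha_p\in V$, $\beta_\ell\in V^*$, and scalars $\gamma,\delta,\phi,\eta$.
Let $\Omega\subset\fr\oplus\fm$ be the open subset on which the two chosen quadruples are frames
and all $\alpha_p,\beta_\ell,\gamma_{p\ell},\phi_\ell,\eta_{r,i}$ are nonzero.
The $\delta_{p\ell}$ are allowed to vanish.

\subsection{The Jacobi identity}

\begin{proposition}\label{prop:jacobi}
There is a linear subspace $\Lambda$ with $\bigwedge^2\ft\subset\Lambda\subset\bigwedge^2\fs$ such that
$$
\Pois_n\cap\,\Omega\longrightarrow R'\times\Lambda\times\Gm^k,
\qquad\pi\longmapsto\bigl((\alpha,\beta),\rho,(\gamma,\phi,\eta)\bigr),
$$
is an isomorphism of schemes.
Here $k$ is the number of scalars $\gamma,\phi,\eta$.
\end{proposition}

\begin{proof}
Two bivectors in~\eqref{eq:table} commute unless one differentiates a block occurring in the coefficient of the other.
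The only blocks that occur in both roles are $v$ and the $e_{p\ell}$.
Thus the only nonzero brackets are
$$
[A_p,B_\ell]=\pm\beta_\ell(\alpha_p)\,\Theta_{p\ell},\qquad
[C_{p\ell},D_{p\ell}]=\pm\Theta_{p\ell},
$$
where $\Theta_{p\ell}=b_pc_\ell y_\ell\,\partial_{a_p}\wedge\partial_{x_p}\wedge\partial_{d_\ell}$.
The weights of the $\Theta_{p\ell}$, the weights in~\eqref{eq:table}, and zero are pairwise distinct.
Decomposing $[\pi,\pi]=0$ by $S$-weight gives the incidence equations~\eqref{eq:incidence}, together with
\begin{gather}
\beta_\ell(\alpha_p)=\pm\gamma_{p\ell}\delta_{p\ell}\qquad\text{for }(p,\ell)\notin I,\label{eq:free}\\
[\rho,\mu]=0\qquad\text{for $\mu$ of type }A,B,C,F,H,\label{eq:linear}\\
[\rho,\rho]=0,\qquad\delta_{p\ell}[\rho,D_{p\ell}]=0.\label{eq:redundant}
\end{gather}
Since $\gamma_{p\ell}$ is invertible, \eqref{eq:free} determines $\delta_{p\ell}$ and imposes nothing further.
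It remains to show that~\eqref{eq:linear} defines a fixed linear space, and that it implies~\eqref{eq:redundant}.

We first solve~\eqref{eq:linear} for fixed complex values of the other parameters.
Write
$$
\rho=q+\sum_sM_s\wedge E_s+\sum_{s,s'}\lambda_{ss'}E_s\wedge E_{s'}.
$$
Here $s,s'$ run over the one-dimensional blocks,
$q$ is a quadratic bivector in the $V$-variables,
and $M_s\in\mathfrak{gl}(V)$ is a linear vector field in those variables.
The Leibniz rule gives
$$
[\rho,A_p]=\Bigl(\pm\iota_{d\alpha_p}q\pm\alpha_p(M_{b_p}-M_{a_p}-M_{x_p})
+\sum_s\bigl(\pm M_s(\alpha_p)+\nu_s\alpha_p\bigr)E_s\Bigr)
\wedge b_p\,\partial_{a_p}\wedge\partial_{x_p}
$$
for certain scalars $\nu_s$.
If this vanishes, then $\alpha_p$ is an eigenvector of $M_s$ for every $s\neq a_p,x_p$.
For a given $s$, at most one index $p$ is excluded, so one of the two frames consists of eigenvectors of $M_s$.
Hence every $M_s$ is a multiple of $E_v$.
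The terms tangent to the $V$-variables now give $\iota_{d\alpha_p}q=\nu\alpha_pE_v$ for a scalar $\nu$.
Applying both sides to $\alpha_p$ gives $\nu=0$.
The $\alpha_p$ span $V$, so $q=0$ and $\rho\in\bigwedge^2\fs$.

For such $\rho$, formula~\eqref{eq:wedge} for the torus $S$ turns~\eqref{eq:linear} into
\begin{equation}\label{eq:Lambda}
\iota_{w(\mu)}\rho\in\bigl\langle E_s:
s\text{ is a one-dimensional block differentiated by }\mu\bigr\rangle
\end{equation}
for $\mu$ of type $A,B,C,F,H$.
For $\mu=B_\ell$ we have used $E_v\wedge\partial_{\beta_\ell}\neq0$.
Let $\Lambda\subset\bigwedge^2\fs$ be defined by~\eqref{eq:Lambda}.
It contains $\bigwedge^2\ft$ and does not depend on the other parameters.
Thus~\eqref{eq:linear} is a linear system in $\rho$ of constant rank over a smooth open subset of $\fm$.
It therefore defines the condition $\rho\in\Lambda$ scheme-theoretically.

Let $\rho\in\Lambda$.
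Then $[\rho,\rho]=0$, since $\fs$ is abelian.
The element $\iota_{w(\mu)}\rho$ is annihilated by $w(\mu)$.
Together with~\eqref{eq:Lambda}, this gives $\iota_{w(B_\ell)}\rho=0$.
For $(p,\ell)\notin I$, it also gives scalars $\kappa_1,\kappa_2,\kappa_3$ with
\begin{align*}
\iota_{w(A_p)}\rho&=\kappa_1(E_{x_p}-E_{a_p}),\\
\iota_{w(C_{p\ell})}\rho&=\kappa_2(E_{x_p}-E_{d_\ell}),\\
\iota_{w(H_{x_p,1})}\rho&=\kappa_3(E_{x_p}-E_{z_{x_p,1}}).
\end{align*}
Each of these three weights contains $x_p$ with coefficient $-1$, and no other block occurs in two of them.
Skew-symmetry of $\rho$ gives $\kappa_i+\kappa_j=0$ for $i\neq j$, so all three scalars vanish.
By~\eqref{eq:relation}, we have $\iota_{w(D_{p\ell})}\rho=0$.
This proves~\eqref{eq:redundant}.
\end{proof}

\subsection{Openness}

\begin{proposition}\label{prop:open}
The scheme $\Pois_n\cap\,\Omega$ is an open subscheme of $\Pois_n^T$.
\end{proposition}

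\begin{proof}
Let $\Sigma$ consist of zero, the weights in~\eqref{eq:table}, and the weights $w(A_p)+w(B_\ell)$.
For $\sigma\in\fg^2_0$, let $\Phi(\sigma)$ be the projection of $[\sigma,\sigma]$ to the $S$-weights outside $\Sigma$.
It vanishes on $\Pois_n^T$.
By the calculation at the start of the preceding proof, it also vanishes on all of $\fr\oplus\fm$.
By Lemma~\ref{lem:nakayama}, it suffices to show that $d\Phi_\pi$ is injective on $\fx$ for $\pi\in\Omega$.

Suppose that $\xi=\sum_w\xi_w\in\fx$ and that all weights of $[\pi,\xi]$ lie in $\Sigma$.
The weight space of $-w(H_{r,i})$ is zero, since $\partial_{u_{r,i}}\wedge\partial_{u_{r,i}}=0$.
By Lemma~\ref{lem:weights}, no $\xi_w$ involves a variable $u_{r,i}$ or $z_{r,i}$ with $i\geq1$.
We eliminate the components of $\xi$ in three steps.

First suppose that a root $r$ has positive coefficient in $w$.
The weight $w+w(H_{r,1})$ involves $u_{r,1}$ and differs from $w(H_{r,1})$, so it is not in $\Sigma$.
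Only one term of $\pi$ has a weight involving $u_{r,1}$.
Hence the corresponding component of $[\pi,\xi]$ is
$$
\eta_{r,1}[H_{r,1},\xi_w]=\pm\eta_{r,1}\,u_{r,1}^2\,\partial_{z_{r,1}}\wedge\frac{\partial\xi_w}{\partial r}.
$$
As $\xi_w$ is divisible by $r$, this vanishes only if $\xi_w=0$.
This step disposes of $-w(A_p)$, $-w(C_{p\ell})$ and $-w(F_\ell)$,
of the negative of the first weight in~\eqref{eq:extra}, and of both signs of the second.
In particular, $\xi$ involves none of the variables $f_\ell,g_\ell,h_\ell$.

Next suppose that some $y_\ell$ has negative coefficient in $w$.
The same argument, with $g_\ell$ in place of $u_{r,1}$, shows that
$$
0=\phi_\ell[F_\ell,\xi_w]
=\pm\phi_\ell\,g_\ell\,\partial_{f_\ell}\wedge\partial_{h_\ell}\wedge\iota_{dy_\ell}\xi_w.
$$
As $\xi_w$ is divisible by $\partial_{y_\ell}$, we obtain $\xi_w=0$.
This disposes of $-w(B_\ell)$ and $-w(D_{p\ell})$,
of the first weight in~\eqref{eq:extra}, and of both signs of the third.

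Only weights of the last kind in~\eqref{eq:extra} remain, so $\xi$ involves only variables of type $e$.
Let $w$ be such a weight, and choose $e_{p\ell}$ with negative coefficient in $w$.
The weight $w+w(C_{p\ell})$ involves three variables of type $e$, so it is not in $\Sigma$.
It involves both $x_p$ and $d_\ell$, and $w(C_{p\ell})$ is the only weight of $\pi$ that does so.
Therefore
$$
0=\gamma_{p\ell}[C_{p\ell},\xi_w]
=\pm\gamma_{p\ell}\,c_\ell\,\partial_{x_p}\wedge\partial_{d_\ell}\wedge\iota_{de_{p\ell}}\xi_w,
$$
and again $\xi_w=0$.
\end{proof}

\subsection{Recovering the blocks}

\begin{proposition}\label{prop:rigid}
Let $\pi,\pi'\in\Pois_n\cap\,\Omega$ be nonresonant.
If $g\in G$ satisfies $g\pi=\pi'$, then $g\in L$.
\end{proposition}

\begin{proof}
By nonresonance, the Lie algebra of the stabilizer of $\pi$ lies in
$$
\fg^1_0=\mathfrak{gl}(V)\oplus\bigoplus_{s\neq v}\C E_s.
$$
This algebra preserves $S$-weights, so an element that annihilates $\pi$ annihilates each summand in~\eqref{eq:pi}.
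Since it annihilates the $A_p$, its $\mathfrak{gl}(V)$-component has a frame of eigenvectors and is scalar.
It therefore lies in $\fs$.
It is then killed by the weights of types $A,B,C,F,H$, so it lies in $\ft$.
Thus $T$ is the identity component of the stabilizer of $\pi$.
The same holds for $\pi'$, and hence $g$ normalizes $T$.

The $T$-weight spaces of $H^0(\PP^n,\mathcal O(1))$ are the blocks and the line spanned by the equation of the hyperplane at infinity.
The element $g$ permutes them, and we must show that the permutation $\tau$ is trivial.
This permutation carries the nonzero $S$-weights of $\pi$ to those of $\pi'$.
Both sets consist of all the weights of types $A,B,C,F,H$ and some weights of type $D$.

The block $v$ is fixed, since it is the only one of dimension three.
The weights of type $H$ are those having a coefficient $2$.
Their negative parts are the edges of disjoint paths $z_{r,0},\ldots,z_{r,n_r}$, and these paths have distinct lengths.
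The root is the only vertex of its path that occurs in a weight of another type.
Hence $\tau$ fixes all roots and all $u_{r,i}$ and $z_{r,i}$.

The only weight involving $v$ and $x_p$ is $w(A_p)$, so $\tau$ fixes $a_p$ and $b_p$.
The only weight involving $f_\ell$ that is not of type $H$ is $w(F_\ell)$.
Thus $\tau$ fixes $h_\ell$ and preserves $\{y_\ell,g_\ell\}$.
It fixes both of these, since $y_\ell$ occurs in another weight and $g_\ell$ does not.
The only weight involving $v$ and $y_\ell$ is $w(B_\ell)$, so $\tau$ fixes $c_\ell$ and $d_\ell$.
Finally, the only weight involving $x_p$ and $d_\ell$ is $w(C_{p\ell})$, so $\tau$ fixes $e_{p\ell}$.
All blocks are fixed, and so is the one remaining weight space.
\end{proof}

\section{Applications to Poisson schemes}\label{sec:applications}

\subsection{The open immersion}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take the configuration of Lemma~\ref{lem:staudt} and apply the construction of Section~\ref{sec:construction}.
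By Propositions~\ref{prop:jacobi} and~\ref{prop:open},
$$
W=R^\circ\times\Lambda\times\Gm^k
$$
is an open subscheme of $\Pois_n^T$.
It is the product of $Z$ with an open subset of an affine space.
Let $W^{\mathrm{nr}}\subset W$ be its nonresonant part.
Translation by $\bigwedge^2\ft\subset\Lambda$ preserves $W$ and its projection to $Z$.
By Proposition~\ref{prop:twist}, the map $W^{\mathrm{nr}}\to Z$ is surjective.
Hence
$$
U=N^-\times N^+\times W^{\mathrm{nr}}
$$
is an open subscheme of some $Z\times\A^m$, and it surjects onto $Z$.

The morphism $\varphi:U\to\Pois_n$ is \'etale by Proposition~\ref{prop:slice}.
Suppose that $g_-g_+\pi=g'_-g'_+\pi'$.
Proposition~\ref{prop:rigid} gives $g_-g_+L=g'_-g'_+L$.
Thus $g_\pm=g'_\pm$, and then $\pi=\pi'$.
An \'etale morphism that is injective on complex points is an open immersion.

It remains to obtain every large $n$.
Increasing the largest $n_r$ by one increases~\eqref{eq:dimension} by two.
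Adding the pair of Lemma~\ref{lem:staudt}(2) to $I$ decreases~\eqref{eq:dimension} by one, and leaves $R^\circ$ unchanged.
\end{proof}

\subsection{Birational types and singularities}

\begin{proof}[Proof of Corollary~\ref{cor:birational}]
Choose a model $Z$ over a number field for a nonempty affine open subset of $Y$, and regard $Z$ as a $\Q$-scheme.
Then $Z_{\overline{\Q}}$ is a disjoint union of varieties, one of which is birational to $Y$.
The part of $U_{\overline{\Q}}$ lying over it is integral, is birational to $Y\times\A^m$, and is open in $(\Pois_n)_{\overline{\Q}}$.
Its closure is the required component.

Now let $Z$ be a smooth affine curve of genus two over $\Q$.
The component dominates $Z$, so it is not unirational.
For every number field $F$, the set $Z(F)$ is finite by Faltings' theorem~\cite{Faltings}.
Hence $U(F)$ is not dense in the nonempty open subset $U\subset\Pois_n$.
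\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:murphy}]
The morphism $U\to Z$ is smooth and surjective, so every singularity type of $Z$ occurs on $U$.
Taking $Z=\operatorname{Spec}\Q[t]/(t^j)$ gives a component of multiplicity $j$.
Taking $Z$ with an embedded point gives an embedded component.
\end{proof}

\subsection{Chow groups and odd cohomology}

We use two results of Chen--Hu.
Let $Y$ be an $N$-dimensional irreducible component of a reduced complex projective scheme $X$,
and let $\widetilde Y$ be a projective resolution of $Y$.
By~\cite[Cor.~1.7]{ChenHu},
\begin{equation}\label{eq:chenhu}
h^{N,N-r}\bigl(\operatorname{Gr}^W_{2N-r}H^{2N-r}(X,\Q)\bigr)\geq h^{r,0}(\widetilde Y)
\qquad(1\leq r\leq N).
\end{equation}
Suppose also that $Y$ rationally dominates a smooth connected projective variety of dimension $r>0$ with a nonzero regular $r$-form.
Then the algebraically trivial classes in $\operatorname{CH}_{N-r}(X)\otimes\Q$ form a space of uncountable dimension,
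by~\cite[Thm.~2.3]{ChenHu}.

\begin{proof}[Proof of Corollary~\ref{cor:chow}]
Let $B$ be the $r$-th power of an elliptic curve over $\Q$.
By Corollary~\ref{cor:birational}, for large $n$ there is a component $Y$ of $X_n$ whose affine cone rationally dominates $B$.
This cone is birational to $Y\times\PP^1$, and $B$ contains no rational curves.
Hence $Y$ itself rationally dominates $B$.
Pulling back an invariant $r$-form gives $h^{r,0}(\widetilde Y)\geq1$.
The two cited results, with $N=\dim Y$, give the first assertion.
For $r=1$, inequality~\eqref{eq:chenhu} gives nonzero cohomology in the odd degree $2N-1$.
A projective variety paved by affine spaces has cohomology only in even degrees.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AST}
M.~Artin, W.~Schelter and J.~Tate,
\emph{Quantum deformations of $\mathrm{GL}_n$},
Comm. Pure Appl. Math. \textbf{44} (1991), 879--895.

\bibitem{Bondal}
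A.~I. Bondal,
\emph{Non-commutative deformations and Poisson brackets on projective spaces},
Max-Planck-Institut preprint MPI/93-67 (1993).

\bibitem{CLN}
D.~Cerveau and A.~Lins Neto,
\emph{Irreducible components of the space of holomorphic foliations of degree two in $\mathbf{CP}(n)$, $n\geq3$},
Ann. of Math. (2) \textbf{143} (1996), 577--612.

\bibitem{ChenHu}
Y.~Chen and W.~Hu,
\emph{Chow groups and odd homology of Chow varieties of space curves},
arXiv:2611.35779.

\bibitem{Faltings}
G.~Faltings,
\emph{Endlichkeitss\"atze f\"ur abelsche Variet\"aten \"uber Zahlk\"orpern},
Invent. Math. \textbf{73} (1983), 349--366.

\bibitem{KM}
M.~Kapovich and J.~J. Millson,
\emph{On representation varieties of Artin groups, projective arrangements and the fundamental groups of smooth complex algebraic varieties},
Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{88} (1998), 5--95.

\bibitem{LP}
R.~Lima and J.~V. Pereira,
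\emph{A characterization of diagonal Poisson structures},
Bull. Lond. Math. Soc. \textbf{46} (2014), 1203--1217.

\bibitem{LPT}
F.~Loray, J.~V. Pereira and F.~Touzet,
\emph{Foliations with trivial canonical bundle on Fano $3$-folds},
Math. Nachr. \textbf{286} (2013), 921--940.

\bibitem{MPS}
M.~Matviichuk, B.~Pym and T.~Schedler,
\emph{A local Torelli theorem for log symplectic manifolds},
arXiv:2010.08692.

\bibitem{Mnev}
N.~E. Mn\"ev,
\emph{The universality theorems on the classification problem of configuration varieties and convex polytopes varieties},
in: Topology and Geometry, Rohlin Seminar, Lecture Notes in Math. 1346, Springer, 1988, 527--543.

\bibitem{Polishchuk}
A.~Polishchuk,
\emph{Algebraic geometry of Poisson brackets},
J. Math. Sci. \textbf{84} (1997), 1413--1444.

\bibitem{Pym}
B.~Pym,
\emph{Constructions and classifications of projective Poisson varieties},
Lett. Math. Phys. \textbf{108} (2018), 573--632.

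\bibitem{PS}
B.~Pym and T.~Schedler,
\emph{Holonomic Poisson manifolds and deformations of elliptic algebras},
in: Geometry and Physics, Vol.~II, Oxford Univ. Press, 2018.

\bibitem{Vakil}
R.~Vakil,
\emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces},
Invent. Math. \textbf{164} (2006), 569--590.

\end{thebibliography}

\end{document}
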